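\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\renewcommand{\div}{\operatorname{div}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bL}{\mathbb L}
\newcommand{\Dt}{\bar D_t}
\newcommand{\vs}{\varsigma}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Stability of spherical rarefaction wave]{Stability of the spherical rarefaction wave for the 3D full compressible Navier-Stokes equations}
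\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spherical rarefaction wave is time-asymptotically stable for the full compressible Navier-Stokes equations in $\R^3$. This wave solves a genuinely multi-dimensional Riemann problem. Its strength is restricted only by the absence of vacuum, and the perturbations need no symmetry. The solution converges uniformly to the inviscid wave at the exact rate $t^{-1/2}$, and the leading error is an explicit hot spot at the centre, independent of the perturbation. The proof rests on a logarithmic degeneracy of the wave at its sonic sphere, which makes a scale-critical problem perturbative.
\end{abstract}

\maketitle

\section{Introduction}

A viscous and heat-conducting ideal gas filling $\R^3$ obeys the system
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\na p=\div\mathcal T,\\
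(\rho E)_t+\div(\rho Eu+pu)=\kappa\Delta\theta+\div(\mathcal Tu).
\end{cases}
\end{equation}
The unknown $U=(\rho,u,\theta)$ consists of the density, velocity and temperature, and
\[
p=R\rho\theta,\qquad E=c_v\theta+\tfrac12|u|^2,\qquad \mathcal T=\mu(\na u+\na u^t)+\lambda\div u\,\mathbb I .
\]
The constants satisfy $R,\mu,\kappa>0$, $2\mu+3\lambda\ge0$ and $c_v=R/(\gamma-1)$ with $\gamma>1$. We write
\[
\alpha=\tfrac{\gamma-1}2,\quad c_p=\gamma c_v,\quad \nu=2\mu+\lambda,\quad
\bL u=\div\mathcal T,\quad Q(\na u)=\mathcal T:\na u\ge0,\quad r=|x|.
\]
We study the Cauchy problem
\begin{equation}\label{data}
U(x,T)=U_0(x),
\end{equation}
for a gas which flows outward at infinity:
\begin{equation}\label{far}
U(x,t)-\Big(\rho_+,\,u_+\frac xr,\,\theta_+\Big)\to0\quad\text{as }r\to\infty,\qquad \rho_+,u_+,\theta_+>0 .
\end{equation}
Since \eqref{ns} is autonomous, the initial time $T$ serves only to fix the initial width of the wave. The large-time behavior is expected to follow the Euler equations, that is, \eqref{ns} with $\mu=\lambda=\kappa=0$, with the Riemann data
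\begin{equation}\label{riemann}
U(x,0)=\Big(\rho_+,\,u_+\frac xr,\,\theta_+\Big).
\end{equation}
The self-similar solutions of this and related radial problems are well known; see Sedov \cite{Se}, Zhang and Zheng \cite{ZZ}, Peng and Lien \cite{PL}, and Chen and Lai \cite{CL}. Below a critical Mach number the solution is a \emph{spherical rarefaction wave}: an expansion surrounding a growing ball of gas at rest.

That Riemann solutions attract viscous flows is by now well understood in one dimension. For rarefaction waves this is due to Matsumura and Nishihara \cite{MN86,MN92}, Liu and Xin \cite{LX}, and Nishihara, Yang and Zhao \cite{NYZ}. Generic weak Riemann solutions were treated by Kang, Vasseur and Wang \cite{KVW}.

In several dimensions, Xin \cite{X} proved the stability of planar rarefaction waves for scalar equations. For the physical system, Li and Wang \cite{LW} treated isentropic flow on $\R\times\mathbb T$. Li, Wang and Wang \cite{LWW}, whose paper is our starting point, treated \eqref{ns} on $\R\times\mathbb T^2$ for waves of any strength. Periodic perturbations and planar shocks followed in \cite{HXY,WW}. Very recently the transverse periodicity was removed: see Duan, Huang, Li and Xu \cite{DHLX} for weak planar rarefaction waves in $\R^3$, Huang and Xu \cite{HX} for weak planar shocks, and \cite{HLWX,LL} for planar contact waves. In all these works the limiting wave depends on one Cartesian coordinate. For the inviscid equations, the long-time stability of smooth radial rarefactive flows is studied by El-Katri \cite{EK}. We know of no time-asymptotic stability theorem for \eqref{ns} toward a non-planar Riemann solution.

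The present paper proves such a theorem for the spherical rarefaction wave. The difficulty is one of scale. In $\R^3$, an energy argument at the parabolic length $\sqrt t$ tolerates perturbations whose $L^2$ norm is a small multiple of $t^{1/4}$. Viscosity, however, acts on a wave whose area grows like $t^2$. It drives an error of size almost $t^{3/4}$, which could focus at the centre. It also deposits entropy near the centre, with a gradient of the critical size $1/t$ and no small factor. We deal with these problems in three steps.

First, the gradient of the wave vanishes logarithmically at the sonic sphere. The large error is therefore only $O(t^{3/4}/\log t)$. We capture it by a radial solution of a symmetric parabolic system. One derivative along the scaling field $t\pa_t+x\cdot\na$ rules out focusing, following an idea of Klainerman and Sideris \cite{KS}. Second, corrections involving first derivatives turn this solution into an approximate solution of \eqref{ns} whose residual is smaller by a factor $t^{-1/2}$. Such corrections are related to the diagonalization of the viscosity in \cite{K,LZ}, and are used for planar waves in \cite{DHLX}. Third, we decouple the entropy from the acoustic variables by an effective velocity, as in low Mach number theory \cite{A}. The entropy can then be given a small weight at the centre and a large weight in the expansion. Weights adapted to wave families go back to Goodman \cite{G}, and a small weight near an entropy wave also appears in \cite{DHLX}.

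We now describe the wave. Put $c_+=\sqrt{\gamma R\theta_+}$, $M=u_+/c_+$ and $\xi=r/t$. An isentropic self-similar Euler flow with radial velocity $v(\xi)$ and sound speed $c(\xi)$ satisfies
\begin{equation}\label{ode}
v'=\frac{2c^2v}{\xi\,[(\xi-v)^2-c^2]},\qquad c'=\alpha\,\frac{\xi-v}{c}\,v',\qquad (v,c)(\infty)=(u_+,c_+).
\end{equation}
By Lemma \ref{l:euler} there is $M_*(\gamma)\in(0,\infty)$ such that vacuum appears exactly when $M\ge M_*$. For $M<M_*$ the solution reaches $(0,c_*)$ at $\xi=c_*$, for some $c_*>0$, and we continue it by this constant. The spherical rarefaction wave is
\begin{equation}\label{wave}
U^E=(\rho^E,u^E,\theta^E)=\Big(\rho_+\Big(\frac c{c_+}\Big)^{1/\alpha},\ v\,\frac xr,\ \theta_+\Big(\frac c{c_+}\Big)^2\Big)\Big(\frac rt\Big).
\end{equation}
It equals a constant $(\rho_*,0,\theta_*)$ for $r\le c_*t$. With $\Lambda(\xi)=(\rho^E\xi^2(\xi-v)/\rho_*)^{1/3}$, define
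\begin{equation}\label{K}
K=\frac1{c_p\rho_*}\int_{c_*}^\infty\Big[\frac{Q(\na u^E)}{\theta^E}+\kappa\Big(\frac{(\theta^E)'}{\theta^E}\Big)^2+2\kappa\frac{(\theta^E)'\Lambda'}{\theta^E\Lambda}\Big]\frac{\xi^2}{\Lambda^2}\,d\xi>0,
\end{equation}
where the integrand is evaluated at $t=1$, and
\begin{equation}\label{G}
G(x,t)=\frac1r\operatorname{erf}\Big(\frac r{\sqrt{4a_*t}}\Big),\qquad a_*=\frac{\kappa}{c_p\rho_*}.
\end{equation}
The function $G$ solves $G_t=a_*\Delta G$ with initial value $1/r$.

To define a smooth profile we use the variables $X=(V,s)$, $V=(z,u)$, given by
\begin{equation}\label{var}
c=\alpha z,\qquad \varrho=\rho_+(c/c_+)^{1/\alpha},\qquad \rho=\varrho\,e^{-s},\qquad \theta=\frac{c^2e^s}{\gamma R}.
\end{equation}
Thus $z$ is a function of the pressure alone and $s$ is a normalized entropy. Put $a(z)=\kappa/(c_p\varrho)$ and $\beta(z)=-2a/(cz)$. The wave \eqref{wave} corresponds to $X=(V^E,0)$, and $V^E=V_*=(z_*,0)$ for $r\le c_*t$. For $r>c_*t$ let
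\begin{equation}\label{sE}
s^E=\frac1{c_p\rho_*\,t\Lambda(\xi)}\int_\xi^\infty\frac{\kappa\Delta\theta^E+Q(\na u^E)}{\theta^E\Lambda^2}\bigg|_{t=1}\xi^2\,d\xi,\qquad
\sigma^E=s^E-\beta(z^E)\div u^E .
\end{equation}
Fix a smooth nondecreasing $\chi$ with $\chi(y)=0$ for $y\le1$ and $\chi(y)=1$ for $y\ge2$. Set $\bar\chi=\chi(y)$ with $y=(r-c_*t)/\sqrt t$, and
\begin{equation}\label{profile}
\bar V=V_*+\bar\chi\,(V^E-V_*),\qquad \bar s=KG+\bar\chi\Big(\sigma^E-\frac Kr\Big)+\beta(\bar z)\div\bar u .
\end{equation}
The smooth profile $\bar U=(\bar\rho,\bar u,\bar\theta)$ is the state corresponding to $\bar X=(\bar V,\bar s)$. Our main result is the following.

\begin{theorem}\label{thm}
Let $\gamma>1$ and $0<M<M_*(\gamma)$. There are positive constants $T_0,\delta_0,C$ such that, if $T\ge T_0$ and
\begin{equation}\label{small}
\delta_1:=\sum_{k=0}^3T^{\frac k2-\frac14}\big\|\na^k\big(U_0-\bar U(\cdot,T)\big)\big\|_{L^2(\R^3)}\le\delta_0,
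\end{equation}
then \eqref{ns}--\eqref{far} has a unique global solution with $\rho$ and $\theta$ bounded away from zero and
\[
U-\bar U\in C([T,\infty);H^3),\qquad \na(u-\bar u,\theta-\bar\theta)\in L^2_{\rm loc}([T,\infty);H^3).
\]
For all $t\ge T$,
\begin{equation}\label{main}
\sup_{x\in\R^3}\big|U-U^E-KG\,(-\rho_*,0,\theta_*)\big|\le\frac C{\sqrt t}\Big[\delta_1\Big(\frac Tt\Big)^{1/8}+\frac1{\log t}\Big].
\end{equation}
In particular, $U$ converges uniformly to the spherical rarefaction wave, and
\begin{equation}\label{limit}
\lim_{t\to\infty}\sqrt t\,\sup_x|\theta-\theta^E|=\frac{K\theta_*}{\sqrt{\pi a_*}}>0,\qquad
\lim_{t\to\infty}\sqrt t\,\sup_x|\rho-\rho^E|=\frac{K\rho_*}{\sqrt{\pi a_*}} .
\end{equation}
\end{theorem}

\begin{remark}
The wave need not be weak, since $\rho_*/\rho_+\to0$ as $M\uparrow M_*$. The width $T$ plays the role of the parameter $1/\varepsilon$ in \cite{MN92,LWW}. For fixed $T$, condition \eqref{small} is just smallness in $H^3(\R^3)$, with no symmetry, spatial weight or zero-mass condition.
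\end{remark}

\begin{remark}
Every solution in Theorem \ref{thm} has the same leading error. The hot spot does not come from a slowly decaying tail of the data, because $\bar U-U^E\in L^2(\R^3)$. A particle which comes to rest at radius $r$ has gained entropy of about $K/r$ in the wave, and heat conduction then spreads this distribution. By \eqref{main}, the velocity and the pressure converge faster, at the rate $O(t^{-1/2}/\log t)$.
\end{remark}

\begin{remark}
We do not treat the vacuum case $M\ge M_*$, the inflow case $u_+<0$, or non-radial far fields.
\end{remark}

Section \ref{s:wave} contains the properties of the wave and of the smooth profile. In Section \ref{s:corr} we construct the approximate solution. The a priori estimates are derived in Section \ref{s:apriori}, and Theorem \ref{thm} is proved in Section \ref{s:proof}.

\section{Rarefaction wave}\label{s:wave}

The qualitative part of the first lemma is known \cite{PL,CL}, and the phase plane method is that of \cite{Se,ZZ}. We give a proof because we need precise bounds at the sonic sphere. Put $L(\vs)=\log(2+1/\vs)$.

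\begin{lemma}\label{l:euler}
There is $M_*=M_*(\gamma)\in(0,\infty)$ with the following properties. If $M\ge M_*$, then $c\to0$ at the left end of the interval of existence of \eqref{ode}. If $0<M<M_*$, then:
\begin{itemize}
\item[(i)] The solution exists on an interval $(c_*,\infty)$ with $c_*>0$. It satisfies $v,v',c'>0$ and tends to $(0,c_*)$ as $\xi\downarrow c_*$. Moreover $c_*/c_+\to0$ as $M\uparrow M_*$.
\item[(ii)] It is a smooth function of $1/\xi$ near $\xi=\infty$. For $\vs=\xi-c_*\in(0,1]$ and $k\ge0$,
\begin{equation}\label{sonic}
|\pa_\xi^k(v,z^E-z_*)|\le C_k\frac{\vs^{1-k}}{L(\vs)},\qquad |\pa_\xi^k(z^E-z_*-v)|\le C_k\frac{\vs^{2-k}}{L(\vs)} .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $I=v/\xi$, $J=c/\xi$ and $P=(1-I)^2-J^2$. In the variable $1/\xi$, the system \eqref{ode} reads
\[
\frac{dv}{d(1/\xi)}=-\frac{2c^2I}P,\qquad \frac{dc}{d(1/\xi)}=-\frac{2\alpha cv(1-I)}P,
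\]
which is regular at $1/\xi=0$. Define $\tau$ by $d\log\xi=-P\,d\tau$. Then
\[
\begin{aligned}
\dot I&=I(P-2J^2)=I\big[(1-I)^2-3J^2\big],\\
\dot J&=J\big(P-2\alpha I(1-I)\big)=J\big[(1-I)(1-\gamma I)-J^2\big].
\end{aligned}
\]
The orbit depends only on $M$, and it leaves the origin with $I/J\to M$. The triangle $\{I,J>0,\ I+J<1\}$ is forward invariant, since $\dot I+\dot J<0$ on its open hypotenuse. Hence $P>0$ and $v',c'>0$. The equilibria in the closed triangle are the three vertices and one interior point, with $I=I_s=2/(3\gamma-1)$. At that point all entries of the Jacobian are negative and the determinant is $(2-6\gamma)I(1-I)J^2<0$. It is therefore a saddle, and exactly one orbit reaches it from the lower left.

Our orbit starts in $\{\dot I>0,\dot J>0\}$. If it stays there, it is this separatrix. Otherwise it enters one of the sets
\[
\Omega_1=\{\dot I<0<\dot J\}\subset\{I<I_s\},\qquad \Omega_2=\{\dot J<0<\dot I\}\subset\{I>I_s\}.
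\]
Both are forward invariant, because $\pa_J\dot I<0$ on $\{\dot I=0\}$ and $\pa_I\dot J<0$ on $\{\dot J=0\}$. By monotonicity, orbits in $\Omega_1$ tend to $(0,1)$ and orbits in $\Omega_2$ tend to $(1,0)$. Entering $\Omega_1$ or $\Omega_2$ is an open condition on $M$. Comparison with the orbits on the two axes shows that small $M$ lead to $\Omega_1$ and large $M$ to $\Omega_2$. By connectedness, exactly one value $M_*$ gives the separatrix, $(0,M_*)$ gives $\Omega_1$, and $(M_*,\infty)$ gives $\Omega_2$.

If $M>M_*$, then $c=J\xi\to0$. The identity $\frac d{d\tau}\log c=-2\alpha I(1-I)$ shows that $c\to0$ also for $M=M_*$. It shows further that $\inf c/c_+\to0$ as $M\uparrow M_*$, since the time spent near the saddle tends to infinity.

Let $M<M_*$. Then $\dot I/I\to-2$, so $I$ is integrable at $\tau=+\infty$. The equation for $\log J$ shows that $P$ is integrable too. Thus $\xi$ decreases to some $c_*>0$ and $(v,c)\to(0,c_*)$. This proves (i).

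As $\dot I/I+2=O(P+I)$, we have $I\asymp e^{-2\tau}$ for large $\tau$. A computation gives
\[
\frac d{d\tau}\frac PI=2(\gamma+1)(1-I)J^2-\big(P+2I(1-I)\big)\frac PI ,
\]
so $P/I\asymp\tau$. Hence $\vs\asymp\int_\tau^\infty P\asymp\tau e^{-2\tau}$. With $\omega=\xi-v-c$ and $q=v/\omega$, this means that $\omega\asymp\vs$ and $q\asymp1/L(\vs)$. Now \eqref{ode} has the form $v'=qh_1$, $c'=qh_2$, with $h_1,h_2$ smooth in $(\xi,v,c)$. Consequently
\[
\omega'=1-q(h_1+h_2),\qquad \omega q'=q\big(h_1-1+q(h_1+h_2)\big).
\]
By induction, for $k\ge1$ the derivative $\pa_\xi^k(v,c)$ is $q\,\omega^{1-k}$ times a smooth function of $(\xi,v,c,q)$. This gives the first bound in \eqref{sonic}, the case $k=0$ following by integration. The second bound follows from $(z^E-v)'=\omega v'/c$.
\end{proof}

From now on $M\in(0,M_*)$ is fixed. Let $D_t=\pa_t+u\cdot\na$. In the variables \eqref{var}, the system \eqref{ns} becomes $\cN(X)=0$, where
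\begin{equation}\label{N}
\cN(X)=\begin{pmatrix}\cN_z\\ \cN_u\\ \cN_s\end{pmatrix}
=\begin{pmatrix}D_tz+c\div u-cH\\ D_tu+e^sc\na z-e^s\varrho^{-1}\bL u\\ D_ts-H\end{pmatrix}
\end{equation}
and
\begin{equation}\label{H}
H=H(X)=\frac{\kappa\Delta\theta+Q(\na u)}{c_p\rho\theta}=ae^s\Big(\Delta s+\frac2z\Delta z\Big)+H_2 .
\end{equation}
Here $H_2$ is a quadratic form in $\na X$ with coefficients smooth in $X$. For $V=(z,u)$ and $\Psi=(\phi,\psi)$ define the bilinear expression
\[
\cB(V,\Psi)=\big(u\cdot\na\phi+\alpha z\div\psi,\ u\cdot\na\psi+\alpha z\na\phi\big).
\]
The isentropic Euler equations say that $F(V):=\pa_tV+\cB(V,V)$ vanishes. For any $V$,
\[
D_t\div u=-c\Delta z-\alpha|\na z|^2-\pa_iu_j\pa_ju_i+\div F_u,\qquad D_tz=-c\div u+F_z .
\]
Since $-\beta c=2a/z$, it follows that
\begin{equation}\label{nf}
D_t(\beta\div u)=H(V,0)-\Gamma(V)+\beta'F_z\div u+\beta\div F_u,
\end{equation}
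where $\Gamma(V)$ is a quadratic form in $\na V$ with coefficients smooth in $V$.

\begin{lemma}\label{l:entropy}
For $r>c_*t$ we have $\sigma^E-K/r=t^{-1}\sigma_0(\xi)$ and
\begin{equation}\label{sig}
(\pa_t+u^E\cdot\na)\sigma^E=\Gamma(V^E).
\end{equation}
The function $\xi\sigma_0$ is smooth in $1/\xi$ near infinity, and $|\pa_\xi^k\sigma_0|\le C_k\vs^{1-k}/L(\vs)$ for $0<\vs\le1$.
\end{lemma}

\begin{proof}
The mass equation gives $(\rho^E\xi^2(\xi-v))'=3\rho^E\xi^2$. Hence
\[
\Lambda'=\frac\Lambda{\xi-v}=\frac{\rho^E\xi^2}{\rho_*\Lambda^2}>0,\qquad \Lambda(c_*)=c_*,
\]
and $t\Lambda$ is constant along particle paths. Write $H(V^E,0)=t^{-2}h(\xi)$. Then \eqref{sE} says that $t\Lambda s^E=\int_\xi^\infty\Lambda'h\,d\xi$. Therefore $(\pa_t+u^E\cdot\na)s^E=H(V^E,0)$, and \eqref{nf} gives \eqref{sig}. Near infinity, $\xi^2h$ and $\Lambda/\xi$ are smooth in $1/\xi$. So are $\xi^2ts^E$ and $\xi\sigma_0$.

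We integrate the term $\Delta\theta^E$ in \eqref{sE} by parts. Since $(\theta^E)'\to0$ as $\xi\downarrow c_*$, we find that $t\Lambda s^E\to K$, with $K$ as in \eqref{K}. Also $t\div u^E\to0$, so $\sigma_0(c_*+)=0$. By \eqref{sig},
\[
(v-\xi)\sigma_0'-\sigma_0=t^2\Gamma(V^E)+Kv/\xi^2 .
\]
This equation is regular at $c_*$. By \eqref{sonic}, the $k$-th derivative of its right side is $O(\vs^{-k}/L(\vs))$. The bounds follow by integration and induction.
\end{proof}

\noindent\textbf{Notation.} We always assume that $t\ge T\ge T_0$ with $T_0$ large. Constants $C$ may depend on the gas, the far field and the number of derivatives, but not on $t$ or $T$. We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and
\[
\ell=\log t,\qquad S=t\pa_t+x\cdot\na,\qquad \Dt=\pa_t+\bar u\cdot\na .
\]
A bar on a function of $z$ means its value at $\bar z$. We use the scaled norms
\[
\|f\|_k=\sum_{j\le k}t^{j/2}\|\na^jf\|,\qquad \|f\|_{k,\infty}=\sum_{j\le k}t^{j/2}\|\na^jf\|_{L^\infty},
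\]
\[
[f]_k=\sup_{x_0\in\R^3}\sum_{j\le k}t^{j/2-3/4}\|\na^jf\|_{L^2(B(x_0,\sqrt t))}.
\]
The norm $\|f\|_{k,\cC}$ is $\|f\|_k$ restricted to the core $\cC=\{r\le c_*t/2\}$. After the change of variables $x\mapsto x/\sqrt t$, Sobolev's inequality and the algebra property of $H^k$ on unit balls give
\begin{equation}\label{sob}
\|f\|_{k-2,\infty}\le C[f]_k\le Ct^{-3/4}\|f\|_k,\qquad \|fg\|_k\le C[f]_k\|g\|_k\qquad(k\ge2).
\end{equation}
For a positive function $\varpi(t)$, we write $f=O_2(\varpi)$ if $\|S^jf\|_k\le C_{j,k}\varpi$ for all $j,k$. We write $f=O_\infty(\varpi)$ if the same holds for $\|S^jf\|_{k,\infty}$. In both classes a spatial derivative gains $t^{-1/2}$. Moreover $O_\infty(\varpi_1)O_2(\varpi_2)=O_2(\varpi_1\varpi_2)$ and $O_2(\varpi)\subset O_\infty(t^{-3/4}\varpi)$.

\begin{lemma}\label{l:profile}
The profile \eqref{profile} has the following properties.
\begin{itemize}
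\item[(i)] The matrix $\na\bar u$ is symmetric and nonnegative, and $|\bar V-V^E|\le Ct^{-1/2}/\ell$.
\item[(ii)] $\na\bar X=O_\infty(t^{-1})$, $S\bar V=O_\infty(t^{-1/2})$, $\bar s=O_\infty(t^{-1/2})$, $\bar s-KG=O_\infty(t^{-1})$ and $\na\bar s=O_2(t^{-1/4})$. On $\{r\ge c_*t/4\}$ we have $\bar s=O_\infty(t^{-1})$.
\item[(iii)] $\Dt\bar z=O_\infty(t^{-1})$, while $\pa_t\bar\varrho+\div(\bar\varrho\bar u)$ and $\Dt\bar s$ are $O_\infty(t^{-3/2})$.
\item[(iv)] $f:=(\cN_z,\cN_u)(\bar X)=O_2(t^{-1/4}/\ell)$ and $\cN_s(\bar X)=O_2(t^{-3/4}/\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
The eigenvalues of $\na\bar u$ are $\pa_r(\bar\chi v)\ge0$ and $\bar\chi v/r\ge0$. With \eqref{sonic} this gives (i).

Let $d=r-c_*t$ and $\Sigma=\{\sqrt t\le d\le2\sqrt t\}$. The shell $\Sigma$ has volume $O(t^{5/2})$, and $L(d/t)\asymp\ell$ on it. The functions $\bar V-V_*$ and $\bar s-KG$ vanish for $d\le\sqrt t$. Since $S\xi=0$ and $Sy=y/2$, Lemmas \ref{l:euler} and \ref{l:entropy} give, for $d\ge\sqrt t$,
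\[
|\na^kS^j(\bar V-V_*)|\le\frac{Cd^{1-k}}{rL(d/t)},\qquad |\na^kS^j(\bar s-KG)|\le\frac{Cd^{-k}}{rL(d/t)} .
\]
In addition, $S\bar V$ is supported in $\Sigma$, and $|\na^kS^jG|\le C(\sqrt t+r)^{-1-k}$ everywhere. Splitting the integral at $d=t^{3/4}$, we see that $\int_{\sqrt t}^\infty d^{-2}L(d/t)^{-2}\,{\rm d}d\le Ct^{-1/2}\ell^{-2}$. These facts give (ii) and
\begin{equation}\label{sym}
\na^2\bar V,\ \na(\bar s-KG)=O_2(t^{-1/4}/\ell),\qquad \na\bar V\otimes\na\bar V,\ \bar s\,\na\bar V=O_2(t^{-1/2}).
\end{equation}

Let $W=V^E-V_*$. Since $F(V^E)=0$,
\[
F(\bar V)=\frac{c_*\chi'(y)}{\sqrt t}\,(v-z^E+z_*)\Big(1,-\frac xr\Big)-\frac{y\chi'(y)}{2t}W+\cB(\bar\chi W,\bar\chi W)-\bar\chi\,\cB(W,W).
\]
This is supported in $\Sigma$. By \eqref{sonic}, each term is $O_\infty(t^{-3/2}/\ell)$ there; the first term needs the second bound in \eqref{sonic}. Hence
\begin{equation}\label{Fbar}
F(\bar V)=O_\infty(t^{-3/2}/\ell),\qquad F(\bar V)=O_2(t^{-1/4}/\ell).
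\end{equation}
The estimate for $f$ follows from \eqref{N}, \eqref{H}, \eqref{sym} and \eqref{Fbar}.

We turn to $\cN_s$. By (ii) and \eqref{sym},
\[
H(\bar X)=H(\bar V,0)+K\bar a\Delta G+O_2(t^{-3/4}/\ell).
\]
On $\{r\ge c_*t\}$, which contains the supports of $\bar a-a_*$ and $\bar u$, the difference $G-1/r$ has Gaussian decay in $r/\sqrt t$. Using $G_t=a_*\Delta G$, \eqref{nf} and \eqref{Fbar}, we obtain
\[
\cN_s(\bar X)=\bar u\cdot\na\frac Kr+\Dt\big(t^{-1}\bar\chi\sigma_0\big)-\Gamma(\bar V)+O_2(t^{-3/4}/\ell).
\]
The three explicit terms vanish for $d\le\sqrt t$, and by \eqref{sig} they cancel for $d\ge2\sqrt t$. On $\Sigma$ each of them is $O_\infty(t^{-2}/\ell)$. Their sum is thus $O_2(t^{-3/4}/\ell)$, which proves (iv).

Finally, (iii) follows from the identities
\[
\Dt\bar z=F_z(\bar V)-\bar c\div\bar u,\qquad \pa_t\bar\varrho+\div(\bar\varrho\bar u)=\frac{\bar\varrho}{\bar c}F_z(\bar V),\qquad \Dt\bar s=H(\bar X)+\cN_s(\bar X).\qedhere
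\]
\end{proof}

\section{Approximate solution}\label{s:corr}

The acoustic residual $f$ is too large for the energy method, and we now remove it. Define
\[
m(z)=\frac\nu{2\varrho}+\alpha a>0,\qquad b(z)=\frac1c\Big(\frac\nu{2\varrho}-\alpha a\Big).
\]
Then
\begin{equation}\label{alg}
m-bc=2\alpha a,\qquad m+bc=\nu/\varrho,\qquad -\beta c=2a/z .
\end{equation}
We shall solve the radial problem
\begin{equation}\label{model}
\cL\Phi=-f-\cB(\Phi,\Phi),\qquad \Phi(T)=0,
\end{equation}
where
\[
\cL\Psi=\pa_t\Psi+\cB(\bar V,\Psi)+\cB(\Psi,\bar V)-\div(\bar m\na\Psi).
\]
A pair $\Psi=(\phi,\psi)$ is called radial if $\phi$ is a radial function and $\psi$ is a radial function times $x/r$. In that case $\operatorname{curl}\psi=0$. Both $\cL$ and $\cB$ preserve this class.

The expansion of the wave enters through the following identity. Since $\na(\bar\varrho\bar c)=(1+\alpha)\bar\varrho\na\bar z$, the terms in $\phi\,\psi\cdot\na\bar z$ cancel after integration by parts, and for any $\Psi$,
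\begin{equation}\label{sign}
\begin{aligned}
\int\bar\varrho\,\Psi\cdot\big[\pa_t\Psi+\cB(\bar V,\Psi)+\cB(\Psi,\bar V)\big]dx
={}&\frac12\frac d{dt}\int\bar\varrho|\Psi|^2dx-\frac12\int\big(\pa_t\bar\varrho+\div(\bar\varrho\bar u)\big)|\Psi|^2dx\\
&+\int\bar\varrho\big(\alpha\phi^2\div\bar u+\psi\cdot(\psi\cdot\na)\bar u\big)dx .
\end{aligned}
\end{equation}
The last integral is nonnegative by Lemma \ref{l:profile}(i).

\begin{lemma}\label{l:lin}
Let $1\le k\le11$ and $\cL\Psi=g$. If $\|\Psi(T)\|_k\le T^{3/4}/\log T$ and $\|g\|_{k-1}\le t^{-1/4}/\ell$ for $t\ge T$, then $\|\Psi\|_k\le Ct^{3/4}/\ell$.
\end{lemma}

\begin{proof}
Put $e_0=\frac12\int\bar\varrho|\Psi|^2dx$ and $e_j=\frac12t^j\|\na^j\Psi\|^2$. By \eqref{sign} and Lemma \ref{l:profile},
\[
te_0'+C^{-1}e_1\le Ct^{-1/2}e_0+Ct\|g\|\sqrt{e_0}.
\]
For $1\le j\le k$, differentiate the equation $j$ times and test with $\na^j\Psi$. In the source term, move one derivative onto $\na^j\Psi$. The operator $\cB(\bar V,\cdot)$ is symmetric hyperbolic and $\na\bar V=O_\infty(t^{-1})$, so
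\[
te_j'+C^{-1}e_{j+1}\le C(e_0+\dots+e_j)+Ct^2\|g\|_{j-1}^2 .
\]
For a small fixed $\eta>0$ and $T_0$ large, the sum $\mathbf e=\sum_{j\le k}\eta^je_j$ therefore satisfies
\[
t\mathbf e'\le\mathbf e+Ct^2\|g\|_{k-1}^2\le\mathbf e+Ct^{3/2}\ell^{-2}.
\]
Integrating the resulting inequality for $\mathbf e/t$ gives $\mathbf e\le Ct^{3/2}\ell^{-2}$.
\end{proof}

Let $\cX$ and $\cY$ be the Banach spaces of radial pairs on $t\ge T$ with the norms
\[
\begin{aligned}
\|\Psi\|_\cX&=\sup_{t\ge T}\ \ell\,t^{-3/4}\big(\|\Psi\|_{11}+\|S\Psi\|_{10}+t\|\na\Psi\|_{9,\cC}\big),\\
\|g\|_\cY&=\sup_{t\ge T}\ \ell\,t^{1/4}\big(\|g\|_{10}+\|Sg\|_9\big).
\end{aligned}
\]
Each function appearing here is required to be continuous in time in the corresponding Sobolev space.

\begin{lemma}\label{l:model}
For $T\ge T_0$, the problem \eqref{model} has a radial solution on $[T,\infty)$ with
\begin{equation}\label{Phi}
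\|\Phi\|_{11}\le C\frac{t^{3/4}}\ell,\qquad \|\Phi\|_{8,\infty}\le C\frac{t^{-1/2}}\ell,\qquad \|\na\Phi\|_{9,\cC}\le C\frac{t^{-1/4}}\ell .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the linear problem.} For $g\in\cY$, let $\Psi$ solve the linear parabolic system $\cL\Psi=g$ with $\Psi(T)=0$. We claim that
\begin{equation}\label{XY}
\|\Psi\|_\cX\le C\|g\|_\cY .
\end{equation}
Lemma \ref{l:lin} bounds $\|\Psi\|_{11}$. Commuting the equation with $S$ gives
\[
\cL S\Psi=Sg+g-\cB(S\bar V,\Psi)-\cB(\Psi,S\bar V)-\div\big((\bar m-S\bar m)\na\Psi\big),\qquad S\Psi(T)=Tg(T).
\]
A priori we know only that $(1+r)^{-1}S\Psi\in L^2$. Uniqueness holds in this weighted class, so $S\Psi$ is the $H^{10}$ solution of this problem. The last three terms of the equation are bounded in $\|\cdot\|_9$ by $Ct^{-1}\|\Psi\|_{11}$. Hence Lemma \ref{l:lin} bounds $\|S\Psi\|_{10}$.

For $r\le c_*t$ the coefficients are constant. Writing $t\pa_t=S-x\cdot\na$, we have there
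\[
c_*(\div\psi,\na\phi)-\frac xt\cdot\na\Psi=g+m(z_*)\Delta\Psi-\frac1tS\Psi .
\]
Let $\pa^j$ be a derivative of order $j\le9$. Let $\hat\Psi=(\hat\phi,\hat\psi)$ be $\pa^j\Psi$ multiplied by a cutoff function of $x/t$ which equals one on $\cC$ and is supported in $r\le3c_*t/4$. Recall that $\|\na\hat\psi\|^2=\|\div\hat\psi\|^2+\|\operatorname{curl}\hat\psi\|^2$ and $\operatorname{curl}\psi=0$. Therefore
\[
c_*\|\na\hat\Psi\|\le\tfrac34c_*\|\na\hat\Psi\|+C\big(\|\pa^jg\|+\|\na^{j+2}\Psi\|+t^{-1}\|\pa^jS\Psi\|+t^{-1}\|\na^j\Psi\|\big).
\]
Thus $t\|\na\Psi\|_{9,\cC}\le C(t\|g\|_9+\|\Psi\|_{11}+\|S\Psi\|_9)$, and \eqref{XY} follows.

\emph{Step 2: local bounds.} Every $\Psi\in\cX$ satisfies
\begin{equation}\label{ul}
[\Psi]_{10}\le Ct^{-5/4}\big(\|\Psi\|_{10}+t\|\na\Psi\|_{9,\cC}\big)\le C\frac{t^{-1/2}}\ell\|\Psi\|_\cX .
\end{equation}
To see this, let $B=B(x_0,\sqrt t)$. If $|x_0|\ge c_*t/4$, then $B$ has at least $t/C$ disjoint images under rotations. As $|\na^j\Psi|$ is radial, $\|\na^j\Psi\|_{L^2(B)}\le Ct^{-1/2}\|\na^j\Psi\|$. If $|x_0|\le c_*t/4$, then $B\subset\cC$. The derivatives are then bounded directly, and
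\[
\|\Psi\|_{L^2(B)}\le C\sqrt t\,\|\Psi\|_{L^6(\cC)}\le C\sqrt t\,\big(\|\na\Psi\|_{L^2(\cC)}+t^{-1}\|\Psi\|\big).
\]

\emph{Step 3: contraction.} We have $S\cB(\Phi,\Psi)=\cB(S\Phi,\Psi)+\cB(\Phi,S\Psi)-\cB(\Phi,\Psi)$. By \eqref{sob},
\[
\|\cB(\Phi,\Psi)\|_{10}+\|S\cB(\Phi,\Psi)\|_9\le Ct^{-1/2}\Big([\Phi]_{10}\big(\|\Psi\|_{11}+\|S\Psi\|_{10}\big)+\|S\Phi\|_9[\Psi]_{10}\Big).
\]
Together with \eqref{ul} this gives
\[
\|\cB(\Phi,\Psi)\|_\cY\le\frac C{\log T}\|\Phi\|_\cX\|\Psi\|_\cX .
\]
Also $\|f\|_\cY\le C$ by Lemma \ref{l:profile}(iv). For $T_0$ large, $\Phi\mapsto-\cL^{-1}(f+\cB(\Phi,\Phi))$ is thus a contraction on a ball in $\cX$ whose radius does not depend on $T$. Its fixed point satisfies \eqref{Phi}, by \eqref{ul} and \eqref{sob}.
\end{proof}

We next record how $\cN$ changes under a perturbation. It has the form
\[
\cN(X)=\pa_tX+A(X)\na X-B(X)\na^2X-B_2(X)(\na X,\na X)
\]
with smooth coefficients. Hence, for $X=X^0+Y$,
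\begin{equation}\label{diff}
\cN(X)-\cN(X^0)=\pa_tY+A(X)\na Y+\big(A(X)-A(X^0)\big)\na X^0-B(X)\na^2Y+\cdots .
\end{equation}
The dots stand for smooth functions of $(X^0,Y)$ multiplied by one of
\begin{equation}\label{dots}
Y\na^2X^0,\qquad Y\na X^0\na X^0,\qquad \na X^0\na Y,\qquad \na Y\na Y .
\end{equation}
Now linearize the explicit terms of \eqref{diff} at $\bar X$, and replace $e^{\bar s}$ by $1$ everywhere except in the coefficient of $\na Y$. For $Y=(\phi,\psi,\zeta)$ this gives the operator
\begin{equation}\label{M}
\cM Y=\begin{pmatrix}
\Dt\phi+\bar c\div\psi+\psi\cdot\na\bar z+\alpha\phi\div\bar u-\bar c\bar a\Delta\zeta-2\alpha\bar a\Delta\phi\\[1mm]
\Dt\psi+e^{\bar s}\bar c\na\phi+\psi\cdot\na\bar u+(\alpha\phi+\bar c\zeta)\na\bar z-\bar\varrho^{-1}\bL\psi\\[1mm]
\Dt\zeta+\psi\cdot\na\bar s-\bar a\Delta\zeta-(2\bar a/\bar z)\Delta\phi
\end{pmatrix}.
\end{equation}

Let $\Phi=(\phi,\psi)$ be the solution from Lemma \ref{l:model}. Our approximate solution is
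\begin{equation}\label{Xt}
\tilde X=\bar X+Y_0,\qquad Y_0=(\phi,\psi,0)+Y_1,\qquad Y_1=(\bar b\div\psi,\,0,\,\bar\beta\div\psi).
\end{equation}

\begin{lemma}\label{l:approx}
We have $\tilde X(T)=\bar X(T)$, $\tilde X-\bar X\in C([T,\infty);H^{10})$, and
\[
\|\tilde X-\bar X\|_{7,\infty}\le C\frac{t^{-1/2}}\ell,\qquad \|\na\tilde X\|_{6,\infty}\le\frac Ct,\qquad \|\cN(\tilde X)\|_3\le C\frac{t^{-3/4}}\ell .
\]
\end{lemma}

\begin{proof}
All but the last estimate follow from \eqref{Phi}, which also gives
\[
\|Y_0\|_{10}\le Ct^{3/4}/\ell,\qquad \|Y_1\|_{10}\le Ct^{1/4}/\ell .
\]
Write $\equiv$ for equality up to terms whose $\|\cdot\|_3$ norm is at most $Ct^{-3/4}/\ell$. In particular, a term bounded by $Ct^{-3/2}\|Y_0\|_6$ or by $Ct^{-1}\|Y_1\|_6$ is $\equiv0$.

Apply \eqref{diff} with $X^0=\bar X$ and $Y=Y_0$. Recall that $\bar s$ and $Y_0$ are pointwise of size $t^{-1/2}$, that $\na\bar X$ is of size $t^{-1}$, and that each further derivative gains $t^{-1/2}$. So the terms \eqref{dots} are $\equiv0$. The same holds for the terms of the types
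\[
Y_0\na^2Y_0,\quad \bar s\na^2Y_0,\quad Y_0Y_0\na\bar X,\quad \bar sY_0\na\bar X,\quad \bar sY_0\na Y_0,\quad Y_0\na Y_1,\quad Y_1\na Y_0 .
\]
Since $\cN_s(\bar X)\equiv0$, we are left with
\begin{equation}\label{left}
\cN(\tilde X)\equiv\big(f+\cB(\Phi,\Phi),\,0\big)+\cM Y_0 .
\end{equation}

Two terms of $\cM Y_0$ feel the hot spot. By Lemma \ref{l:profile}(ii) and \eqref{Phi},
\[
\|\psi\cdot\na\bar s\|_3\le C\|\psi\|_{3,\infty}\|\na\bar s\|_3\le Ct^{-3/4}/\ell,
\]
\[
\|(e^{\bar s}-1)\na\phi\|_3\le Ct^{-1/2}\|\na\phi\|_{3,\cC}+Ct^{-1}\|\na\phi\|_3\le Ct^{-3/4}/\ell .
\]
The second equation of \eqref{model} gives $\|\Dt\psi+\bar c\na\phi\|_4\le Ct^{-1/4}/\ell$. Taking the divergence, we get $\Dt\div\psi\equiv-\bar c\Delta\phi$. By Lemma \ref{l:profile}(iii), it follows that
\[
\Dt Y_1\equiv-(\bar b,0,\bar\beta)\,\bar c\Delta\phi .
\]
Furthermore, $\na^2Y_1$, $Y_1\na\bar X$ and $\bar s\na Y_1$ are $\equiv0$, and $\div(\bar m\na\Phi)\equiv\bar m\Delta\Phi$. Since $\psi$ is curl free, $\na\div\psi=\Delta\psi$ and $\bL\psi=\nu\Delta\psi$. Inserting \eqref{model} into \eqref{left}, we arrive at
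\[
\cN(\tilde X)\equiv\Big((\bar m-\bar b\bar c-2\alpha\bar a)\Delta\phi,\ \ (\bar m+\bar b\bar c-\nu/\bar\varrho)\Delta\psi,\ \ -(\bar\beta\bar c+2\bar a/\bar z)\Delta\phi\Big).
\]
The right side vanishes by \eqref{alg}.
\end{proof}

\section{A priori estimates}\label{s:apriori}

No symmetry is assumed from here on. Let $\tilde U$ be the state corresponding to $\tilde X$. For a solution $U$ of \eqref{ns}, we measure the perturbation in both sets of variables:
\[
Z=U-\tilde U=(n,\psi,\vartheta),\qquad Y=X-\tilde X=(\phi,\psi,\zeta).
\]
The letters $\phi,\psi$ no longer refer to $\Phi$.

\begin{proposition}[A priori estimates]\label{p:apriori}
There are constants $\delta\in(0,1]$, $T_0$ and $C_0\ge1$ with the following property. Let $T\ge T_0$, and let $U$ solve \eqref{ns} on $[T,T_1]$ with $Z\in C([T,T_1];H^3)$, $(\psi,\vartheta)\in L^2(T,T_1;H^4)$ and
\begin{equation}\label{assume}
\|Z(t)\|_3\le\delta\,t^{1/4}.
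\end{equation}
Then, on $[T,T_1]$,
\begin{equation}\label{apriori}
\|Z(t)\|_3\le C_0\Big[\Big(\frac tT\Big)^{1/8}\|Z(T)\|_3+\frac{t^{1/4}}{\log t}\Big].
\end{equation}
\end{proposition}

Throughout this section we assume \eqref{assume}, and the constants $C$ do not depend on $\delta\le1$. Put
\[
\ve=\delta+\frac1{\log T},\qquad \Xi=\frac{t^{1/4}}\ell,\qquad \cD=\|n\|_3+\|(\psi,\vartheta)\|_4 .
\]
Note that $t^{-1/2}\le\ve$ and $t\|\cN(\tilde X)\|_3\le C\Xi$. By \eqref{sob}, $\|Z\|_{1,\infty}\le C[Z]_3\le C\delta t^{-1/2}$. So $\rho$ and $\theta$ stay in a fixed compact subset of $(0,\infty)$. The change of variables \eqref{var} then gives
\begin{equation}\label{equiv}
\|Y\|\asymp\|Z\|,\qquad \|Y\|_3\asymp\|Z\|_3,\qquad \|\na Z\|\le C\|\na Y\|+Ct^{-1}\|Y\| .
\end{equation}

We begin with the $L^2$ estimate. The essential point is the small coefficient $1/8$, obtained although $t\na\bar s$ is not small.

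\begin{lemma}\label{l:basic}
There is a functional $\cE_0\ge0$ such that
\[
C^{-1}\|Z\|^2-Ct^{-1}\|Z\|_3^2\le\cE_0\le C\|Z\|^2+Ct^{-1}\|Z\|_3^2
\]
and
\begin{equation}\label{basic}
t\cE_0'+C^{-1}t\|\na Z\|^2\le\tfrac18\cE_0+C\ve\|Z\|_3^2+C\Xi\|Z\|_3 .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{diff} with $X^0=\tilde X$. By Lemma \ref{l:approx} and \eqref{assume},
\[
\|X-\bar X\|_{1,\infty}+\|\tilde X-\bar X\|_{2,\infty}\le C\ve t^{-1/2}.
\]
Replacing the first-order and zeroth-order coefficients by those of $\cM$ therefore costs $C\ve t^{-1}\|Y\|_2$ in the norm $\|\cdot\|_1$. Replacing $B(X)$ by $B(\bar V,0)$ and dropping the terms \eqref{dots} costs $Ct^{-3/2}\|Y\|_3$. Thus
\begin{equation}\label{MY}
\cM Y=\cR,\qquad t\|\cR\|_1\le C(\ve\|Y\|_3+\Xi).
\end{equation}

Introduce $\check Y=(\phi,\check\psi,\check\zeta)$, where
\[
\check\psi=\psi-\bar a\na\zeta,\qquad \check\zeta=\zeta-\bar\beta\div\psi .
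\]
Then $\|\check Y-Y\|_2\le Ct^{-1/2}\|Y\|_3$. In this proof, $\cong$ means equality up to terms whose $L^2$ norm is at most $Ct^{-1}(\ve\|Y\|_3+\Xi)$. By \eqref{M} and \eqref{MY},
\[
\|\Dt\zeta\|_1+\|\Dt\psi+e^{\bar s}\bar c\na\phi\|_1\le Ct^{-1}(\|Y\|_3+\Xi).
\]
A derivative gains $t^{-1/2}$, so Lemma \ref{l:profile} and \eqref{alg} give
\[
\Dt(\bar a\na\zeta)\cong0,\qquad \Dt(\bar\beta\div\psi)\cong-\bar\beta\bar c\Delta\phi=\frac{2\bar a}{\bar z}\Delta\phi .
\]
Moreover, $\na^2(\check Y-Y)\cong0$, $(\check Y-Y)\na\bar X\cong0$ and $\div\psi-\bar a\Delta\zeta\cong\div\check\psi$. Hence \eqref{MY} becomes
\begin{equation}\label{diag}
\begin{cases}
\Dt\phi+\bar c\div\check\psi+\check\psi\cdot\na\bar z+\alpha\phi\div\bar u\cong2\alpha\bar a\Delta\phi,\\
\Dt\check\psi+e^{\bar s}\bar c\na\phi+\check\psi\cdot\na\bar u+\alpha\phi\na\bar z\cong\bar\varrho^{-1}\bL\check\psi-\bar c\,\check\zeta\,\na\bar z,\\
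\Dt\check\zeta\cong\bar a\Delta\check\zeta-\check\psi\cdot\na\bar s .
\end{cases}
\end{equation}
The entropy is now coupled to the other unknowns only by terms of order zero. We may therefore choose its weight freely.

For $\eta\in(0,1)$, let $w=w(r/t)$ be smooth and nondecreasing in $r$, with $w=\eta^2$ for $r\le c_*t/4$ and $w=\eta^{-2}$ for $r\ge c_*t/2$. Since $\bar u=0$ where $w$ varies, $\Dt w\le0$. Define
\[
\cE_0=\frac12\int\bar\varrho\big(\phi^2+e^{-\bar s}|\check\psi|^2+w\check\zeta^2\big)dx .
\]
Multiply the equations \eqref{diag} by $\bar\varrho\phi$, $\bar\varrho e^{-\bar s}\check\psi$ and $\bar\varrho w\check\zeta$, and integrate. The factor $e^{-\bar s}$ cancels $e^{\bar s}$ in the pressure term. In the time derivative it produces $\Dt\bar s=O(t^{-3/2})$. Elsewhere it can be replaced by $1$ at the cost $Ct^{-3/2}\|Y\|_3^2$. The acoustic terms then combine as in \eqref{sign}, and the resulting expansion term has the good sign. When we integrate the viscous terms by parts, derivatives of the weights cost $C_\eta t^{-1}\|\check Y\|\|\na\check Y\|\le C_\eta t^{-3/2}\|Y\|_3^2$. Since $\mu+\lambda>0$, we obtain
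\[
\cE_0'+C_\eta^{-1}\|\na\check Y\|^2\le\int\bar\varrho\big(\bar c|\na\bar z|+w|\na\bar s|\big)|\check\psi||\check\zeta|\,dx+\frac{C_\eta}t\big(\ve\|Y\|_3+\Xi\big)\|Y\|_3 .
\]

On the support of $\na\bar z$ we have $\eta\sqrt w=1$, so $\bar c|\na\bar z|\le C\eta\sqrt w/t$. For $r\le c_*t/4$ we have $w|\na\bar s|\le C\eta\sqrt w/t$. For $r\ge c_*t/4$, Lemma \ref{l:profile}(ii) gives $w|\na\bar s|\le C_\eta t^{-3/2}$. The integral is thus at most
\[
C\eta\,t^{-1}\cE_0+C_\eta t^{-3/2}\|Y\|_3^2,
\]
with $C$ independent of $\eta$. We fix $\eta$ so that $C\eta\le1/8$. The lemma then follows from \eqref{equiv} and the bound on $\check Y-Y$.
\end{proof}

The derivatives are estimated in the physical variables by the method of Matsumura and Nishida \cite{MNi}. Put $A_j=t^{j/2}\|\na^jZ\|$ for $j\le3$, and $A_4=t^2\|\na^4(\psi,\vartheta)\|$.

\begin{lemma}\label{l:high}
For $k=1,2,3$ there are functionals $\cE_k$ such that
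\[
C^{-1}A_k^2-Ct^{-1/2}\|Z\|_3^2\le\cE_k\le CA_k^2+Ct^{-1/2}\|Z\|_3^2
\]
and
\begin{equation}\label{high}
t\cE_k'+C^{-1}A_{k+1}^2\le C\big(\|Z\|_k^2+\ve\cD^2+\Xi\|Z\|_3\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $(n_k,\psi_k,\vartheta_k)=\pa^kZ$, where $\pa^k$ is any derivative of order $k$. Sums below run over all such derivatives. Subtracting the equations for $U$ and $\tilde U$ and applying $\pa^k$ gives
\begin{equation}\label{prim}
\begin{cases}
D_tn_k+\rho\div\psi_k=g_k^1,\\
D_t\psi_k+R\frac\theta\rho\na n_k+R\na\vartheta_k-\frac1\rho\bL\psi_k=g_k^2,\\
c_vD_t\vartheta_k+R\theta\div\psi_k-\frac\kappa\rho\Delta\vartheta_k=g_k^3 .
\end{cases}
\end{equation}
We claim that
\begin{equation}\label{gk}
t^{1+k/2}\|g_k\|\le C\big(\|Z\|_k+\ve\cD+\Xi\big).
\end{equation}
There are three kinds of terms in $g_k$.

The first is $\pa^k$ of the residual of $\tilde U$. This residual is a smooth matrix function of $\tilde X$ times $\cN(\tilde X)$, so it contributes $C\Xi$.

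The second kind consists of the commutators $[\pa^k,h(U)]\na Z$ and $[\pa^k,h(U)]\na^2(\psi,\vartheta)$ with $h$ smooth. Write $h(U)=h(\tilde U)+h_1$. Then $\|\na h(\tilde U)\|_{2,\infty}\le C/t$ and $\|h_1\|_3\le C\delta t^{1/4}$. For the first commutator, the product estimate in $H^2$ gives
\[
t^{k/2}\big\|[\pa^k,h(U)]\na Z\big\|\le Ct^{-1}\|Z\|_k+Ct^{-1/4}\|\na h_1\|_2\|\na Z\|_2\le Ct^{-1}\big(\|Z\|_k+\delta\|Z\|_3\big).
\]
The second commutator contains one more derivative of $(\psi,\vartheta)$. The same argument bounds it by $Ct^{-3/2}\cD$.

The third kind is $\pa^k$ of a smooth function $h(\tilde U,Z)$ multiplied by one of
\[
Z\na\tilde U,\qquad Z\na^2\tilde U,\qquad Z\na\tilde U\na\tilde U,\qquad \na\tilde u\na\psi,\qquad \na\psi\na\psi .
\]
The term $h(\tilde U,0)Z\na\tilde U$ is bounded in $\|\cdot\|_k$ by $Ct^{-1}\|Z\|_k$. All remaining terms are bounded in $\|\cdot\|_3$ by $Ct^{-3/2}\cD$. This follows from \eqref{sob} and Moser's inequality $\|\na\psi\na\psi\|_3\le C\|\na\psi\|_{L^\infty}\|\na\psi\|_3$. This proves \eqref{gk}.

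Multiply \eqref{prim} by $R\frac\theta\rho n_k$, $\rho\psi_k$ and $\frac\rho\theta\vartheta_k$, and put
\[
e_k=\frac{t^k}2\sum\int\Big(R\frac\theta\rho n_k^2+\rho|\psi_k|^2+c_v\frac\rho\theta\vartheta_k^2\Big)dx\asymp A_k^2 .
\]
For $k=3$ the computation is justified by mollification, as usual. The first-order terms combine into $R\theta\div(n_k\psi_k)+R\rho\div(\vartheta_k\psi_k)$. By \eqref{ns} and \eqref{sob},
\[
|\na U|+|D_t\rho|\le Ct^{-1},\qquad |D_t\theta|\le Ct^{-1}+Ct^{-7/4}\cD .
\]
The last term contributes at most $Ct^{-3/4}\cD\|Z\|_3^2\le C\ve\cD^2$ to $te_k'$. With \eqref{gk} we get
\begin{equation}\label{ek}
te_k'+C^{-1}t^{k+1}\|\na^{k+1}(\psi,\vartheta)\|^2\le C\big(\|Z\|_k^2+\ve\cD^2+\Xi\|Z\|_3\big).
\end{equation}
This is \eqref{high} for $k=3$, with $\cE_3=e_3$.

For $k=1,2$ let $i_k=t^k\sum\int\psi_k\cdot\na n_k\,dx$. Then $|i_k|\le Ct^{-1/2}\|Z\|_3^2$ and
\[
ti_k'=ki_k+t^{k+1}\sum\int\big(\pa_t\psi_k\cdot\na n_k-\pa_tn_k\div\psi_k\big)dx .
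\]
We substitute \eqref{prim}. The viscous term and $g_k$ contribute at most $Ct^{-1/2}(\cD+\Xi)\|Z\|_3$. The term $R\frac\theta\rho|\na n_k|^2$ has the good sign, and the other terms are treated by Cauchy's inequality. Thus
\[
ti_k'+C^{-1}t^{k+1}\|\na^{k+1}n\|^2\le Ct^{k+1}\|\na^{k+1}(\psi,\vartheta)\|^2+C\big(\ve\cD^2+\Xi\|Z\|_3\big).
\]
Adding a small fixed multiple of this inequality to \eqref{ek} gives \eqref{high}, with $\cE_k=e_k+\eta_1i_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:apriori}]
Let $\cE=\sum_{k=0}^3\eta_2^k\cE_k$, and add \eqref{basic} and \eqref{high} with these weights. For $1\le j\le3$, the term $A_j^2$ occurs on the left with coefficient $C^{-1}\eta_2^{j-1}$ and on the right with coefficient at most $C\eta_2^j$. The term $A_0^2\le C\cE_0+Ct^{-1}\cD^2$ occurs on the right with coefficient at most $C\eta_2$. For a sufficiently small fixed $\eta_2$, we conclude that
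\[
t\cE'+C^{-1}A_4^2\le\tfrac3{16}\cE_0+C\ve\cD^2+C\Xi\|Z\|_3 .
\]
For $T_0$ large we have $\cE\asymp\|Z\|_3^2$, $\cE_0\le\cE+Ct^{-1/2}\cD^2$ and $\cD^2\le C(\cE+A_4^2)$. Now choose $\delta$ small and $T_0$ large, so that $\ve$ is small. Then
\[
t\cE'\le\tfrac14\cE+C\,\Xi\sqrt\cE .
\]
It follows that $(t^{-1/8}\sqrt\cE)'\le Ct^{-7/8}/\log t$. Since $\int_T^t\tau^{-7/8}(\log\tau)^{-1}d\tau\le Ct^{1/8}/\log t$, we obtain \eqref{apriori}.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{s:proof}

The equations for $Z$ form a symmetrizable hyperbolic-parabolic system. By Lemma \ref{l:approx}, its background has bounded derivatives and its source lies in $H^3$. The standard local theory \cite{K,MNi} gives a unique solution in the class of Proposition \ref{p:apriori}. The solution can be continued as long as $\|Z\|_{H^3}$ stays bounded and $\rho,\theta$ stay bounded away from zero.

Since $\tilde U(T)=\bar U(T)$, we have $\|Z(T)\|_3=\delta_1T^{1/4}$. Take $\delta_0=\delta/(4C_0)$, and enlarge $T_0$ so that $C_0/\log T_0\le\delta/4$. As long as \eqref{assume} holds, \eqref{apriori} improves it to $\|Z\|_3\le\frac12\delta t^{1/4}$. By continuity, the solution is global and \eqref{apriori} holds for all $t\ge T$. The stated regularity follows because $\tilde U-\bar U\in C([T,\infty);H^{10})$.

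By \eqref{sob}, \eqref{apriori} and Lemma \ref{l:approx},
\[
\sup_x|U-\bar U|\le Ct^{-3/4}\|Z\|_3+C\frac{t^{-1/2}}\ell\le\frac C{\sqrt t}\Big[\delta_1\Big(\frac Tt\Big)^{1/8}+\frac1\ell\Big].
\]
By Lemma \ref{l:profile}, $\bar V=V^E+O(t^{-1/2}/\ell)$ and $\bar s=KG+O(t^{-1})$. Hence \eqref{var} gives
\[
\bar U=U^E+KG\,(-\rho^E,0,\theta^E)+O(t^{-1/2}/\ell).
\]
Here $(\rho^E,\theta^E)=(\rho_*,\theta_*)$ for $r\le c_*t$, while $G\le C/t$ for $r\ge c_*t$. This proves \eqref{main}. Finally, $\sup_xG=G(0,t)=(\pi a_*t)^{-1/2}$, so \eqref{limit} follows from \eqref{main}. \qed

\end{document}
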